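\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bG}{\mathbf G}
\newcommand{\bX}{\mathbf X}
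\newcommand{\bZ}{\mathbf Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Bernstein morphisms without sphericity]{Bernstein morphisms and the Plancherel decomposition without sphericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a real reductive group act algebraically on a smooth quasi-affine variety $X$, preserving a volume. We decompose $L^2(X)$, with exact multiplicities, in terms of the discrete spectra of finitely many boundary degenerations of $X$. The variety need not be spherical or homogeneous; for instance it can be $G/H$ for any reductive subgroup $H$. We construct Bernstein morphisms and unitary scattering operators indexed by the little Weyl group, and we prove a geometric lemma for them.
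\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Bernstein morphisms}\label{ssec assumptions}

Let $\bG$ be a connected reductive group over $\bbR$, and let $\bX$ be a smooth, geometrically irreducible, quasi-affine $\bG$-variety. Write $G$ and $X$ for the sets of real points. We assume that $X\neq\emptyset$, and that a positive power of the canonical bundle of $\bX$ has a nowhere vanishing invariant section. This gives an invariant measure $dx$ on $X$, and the problem is to decompose $L^2(X)$.

\medskip

Suppose for a moment that $X$ is homogeneous and \emph{real spherical}, meaning that a minimal parabolic subgroup has an open orbit.\footnote{Quasi-affineness is then automatic. The open orbit is affine, and evaluating the invariant section on vector fields from the parabolic gives a non-zero regular function vanishing outside of it.} Then $X$ has \emph{boundary degenerations} $X_I$, indexed by the subsets $I$ of a set of simple roots $\Sigma$. A vector group $\fa_I$ acts on $X_I$ commuting with $G$, so that $L^2(X_I)=\int^\oplus_{\fa_I}L^2(X_I,\lambda)\,d\lambda$. Let $L^2(X_I,\lambda)_{\disc}$ be the closed span of the irreducible subrepresentations of the fiber, and let $L^2(X_I)_{\disc}$ be the integral of these subspaces. J. Bernstein suggested that $L^2(X)$ is assembled from these pieces. Delorme, Knop, Kr\"otz and Schlichtkrull proved:

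\begin{theorem*}[\cite{DKKS}]
Suppose that $X$ is homogeneous and real spherical. Then there is a surjective $G$-map
$$\bigoplus_{I\subset\Sigma}L^2(X_I)_{\disc}\to L^2(X),$$
whose source and target have equivalent Plancherel measures.
\end{theorem*}

The components of this map are the \emph{Bernstein morphisms}. When $X$ is a group, Yom Din \cite[\S5]{Yo} describes their expected relation to Casselman's pairing and to second adjointness.

\medskip

For a Plancherel formula one also needs the kernel. Sakellaridis and Venkatesh \cite[Theorem 7.3.1]{SV} express it through scattering operators, for wavefront spherical varieties of split $p$-adic groups, assuming their discrete series conjecture and a generic injectivity condition. Delorme \cite{De} obtains a real spherical analog, conditional on an analog of that conjecture. Kuit and Sayag \cite{KuSa} determine the most continuous part for real spherical spaces.

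\subsection{Dropping sphericity}

The geometric objects above exist in general. Knop \cite{Kn1}, and over the reals Knop and Kr\"otz \cite{KK}, attach to any $\bX$ a Euclidean space $\fa_X$, a reflection group $W$ with simple roots $\Sigma$, and degenerations $\bX_I$. Let $\fa_I^+$ be the open face of the Weyl chamber which spans $\fa_I$. We prove that these objects always govern the spectrum.

\begin{theorem*}[Theorems \ref{thm B} and \ref{thm Plancherel}]
For every $X$ as in the first paragraph there are Bernstein morphisms $B_I:L^2(X_I)\to L^2(X)$, and they restrict to a unitary isomorphism
$$\bigoplus_{I\subset\Sigma}\ \int^\oplus_{\fa_I^+}L^2(X_I,\lambda)_{\disc}\,d\lambda\ \xrightarrow{\ \cong\ }\ L^2(X).$$
\end{theorem*}

\begin{remark*}
The theorem applies to $G/H$ with $H$ reductive or unipotent, to linear representations of semisimple groups, and to products of such spaces. Its assumptions are also preserved under restriction to a connected reductive subgroup. Outside the spherical case, the general results that we found in the literature concern the support of the Plancherel measure: the temperedness criterion of Benoist and Kobayashi \cite{BK}, and the asymptotic support found by Harris and Oshima \cite{HO}.
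\end{remark*}

\subsection{Scattering operators}

The relations between the $B_I$ have the form found in \cite{SV}. Put $W(I,J):=\{w\in W\mid wI=J\}$.

\begin{theorem*}[Theorem \ref{thm scattering}]
For $w\in W(I,J)$ there is a unique unitary $G$-map $S_w:L^2(X_I)\to L^2(X_J)$ which intertwines the actions of $\fa_I$ and $\fa_J$ through $w$ and satisfies $B_JS_w=B_I$. The adjoints of the $B_I$ identify $L^2(X)$ with the invariants of the $S_w$ in $\bigoplus_IL^2(X_I)_{\disc}$.
\end{theorem*}

We also compute $B_J^*B_I$ as a sum over $W_J\backslash W/W_I$ (Theorem \ref{thm geometric}), in analogy with the geometric lemma for parabolic restriction of a parabolic induction.

\subsection{Exponents}

The degenerations $X_I$ correspond to the \emph{central} invariant valuations of $\bbR(\bX)$. For homogeneous real spherical $X$ these account for all the ways of going to infinity, and the proofs cited above depend on that. In general there are many other directions, and we have to show that they contribute no further continuous spectrum.

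\medskip

We do this by studying exponents. A representation in the spectrum gives, by Casselman's submodule theorem, a distribution on $X$ which transforms under the minimal parabolic with some exponent $\Lambda$. We move its support to infinity along a cocharacter $Y$, and obtain an invariant valuation. For suitable $Y$ this leads to an inequality $\re\la\Lambda,Y\ra\ge0$. The main point is that \emph{equality forces the valuation to be central} (Proposition \ref{prop key}). Intertwining operators let us replace $Y$ by $-Y$, so equality does hold. Taking $Y$ close to $\pm\im\Lambda$ then gives both the completeness and the unitarity of scattering.

\medskip

Several ingredients are borrowed. The use of non-integral reflections and limits of stabilizers to constrain $\re\Lambda$ is due to Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS}, in the real spherical case. Recognizing central valuations by the moment map is Knop's idea \cite{Kn1}. Matching $X$ with $X_I$ along an open set stable under the minimal parabolic comes from \cite{DKKS}. The construction of $B_I$ is a version of Bernstein's argument as presented in \cite{SV}, and the reduction to corank one goes back to Harish-Chandra. The analytic results of \cite{DKKS}, \cite{KKOS} and \cite{De} are not used.

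\subsection{What is not done}

As in the spherical case, we do not classify the discrete spectra $L^2(X_I,\lambda)_{\disc}$, which may now have infinite multiplicities. The proof uses Knop's invariant differential operators, so it does not apply over $p$-adic fields.

\section{Setting and notations}

\subsection{The group}

Bold letters denote real varieties, and ordinary letters their real points. Fix a minimal parabolic $P=MAN$, where, as an exception, $A=\exp\fa$ is the identity component in a maximal split torus $\mathbf A$. Let $\rho$ be the half sum of the roots in $\fn$. Choose a Cartan subalgebra $\mathfrak t\subset\fm$, put $\fj:=\fa\oplus i\mathfrak t$, and let $W_G$ be the Weyl group of $(\fg_\bbC,\fj_\bbC)$. Choose compatible positive roots, with half sum $\rho_B$.

The trace form $\la\cdot,\cdot\ra$ of a faithful algebraic representation is positive definite on $\fj$, and rational with respect to the cocharacter lattice. We use it to identify $\fg$, $\fj$ and their subspaces of the form $\fa_X$, $\fa_I$ with their duals. Real and imaginary parts in $\fj_\bbC$ are taken relative to $\fj$.

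\medskip

On any unitary representation of $G$, the infinitesimal character $\theta\in\fj_\bbC/W_G$ defines a projection-valued measure, which is respected by bounded $G$-maps. Principal series $\Ind_P^G(\sigma\otimes e^\Lambda)$, with $\sigma\in\hat M$ and $\Lambda\in\fa_\bbC$, are smooth and normalized. We use two standard facts about them.
\begin{enumerate}
\item[(P1)] The smooth vectors of an irreducible unitary representation embed continuously into a principal series (the theorems of Casselman and of Casselman--Wallach, \cite[Chapters 3 and 11]{Wa}).
\item[(P2)] There is an integer $n_0\ge1$ such that $\Ind_P^G(\sigma\otimes e^\Lambda)\cong\Ind_P^G(s_\alpha\sigma\otimes e^{s_\alpha\Lambda})$ for every $\sigma$ and every simple root $\alpha$ of $(\fg,\fa)$ with $\la\Lambda,n_0\alpha^\vee\ra\notin\bbZ$. This is the invertibility of the rank one intertwining operators of \cite{KnSt} at non-integral parameters; see also \cite{KKOS}.
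\end{enumerate}

\subsection{The variety}

An $\mathbf{AN}$-eigenfunction $f\in\bbR(\bX)$ has \emph{weight} $\chi$ if $f(a^{-1}x)=a^\chi f(x)$. Let $\fa_X\subset\fa$ be the span of these weights. A $\bG$-invariant $\mathbb Q$-valued valuation $v$ of $\bbR(\bX)$ is \emph{central} if it vanishes on the non-zero $\mathbf{AN}$-invariant functions. In that case there is a unique $Y\in\fa_X$ with $v(f)=-\la\chi,Y\ra$ for all $f$ of weight $\chi$. (This sign is opposite to the usual one.)

Let $\fj_X\subset\fj$ be the span of the highest weights of $\bbC[\bX]$; it contains $\fa_X$. Let $W^\bbC$ be the little Weyl group of $\bX_\bbC$, realized as a subgroup of $W_G$ preserving $\fj_X$ and $\rho_B+\fj_X$ (\cite{Kn1}, \cite{Kn2}).

\begin{theorem}[Knop--Kr\"otz, {\cite[\S\S4--9]{KK}}]\label{thm KK}\
\begin{enumerate}
\item The map $v\mapsto Y$ is a bijection from the central valuations onto the rational points of a closed chamber $\cC$ of a finite reflection group $W$ of $\fa_X$. The group $W$ is induced by the stabilizer of $\fa_X$ in $W^\bbC$, and $\cC$ lies in a closed chamber of $W^\bbC$.
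\item There are a $\mathbf P$-eigenfunction $F\in\bbR[\bX]$ and a parabolic $\mathbf L\mathbf U_X\supset\mathbf P$ such that $\mathring\bX:=\{F\ne0\}$ is affine and decomposes as $\mathbf U_X\times\bX_{\mathrm{el}}$. Here $\bX_{\mathrm{el}}$ is $\mathbf L$-stable, and $\mathbf L\cap\mathbf N$ acts on it trivially.
\item Let $\mathbf A$ act on $\mathring\bX$ from the right by $(n,x)\cdot a:=(n,ax)$. The central valuation corresponding to $Y$ is $v_Y(f)=\operatorname{ord}_{s=0}f(x\cdot s^Y)$, where $s^Y:=\exp(Y\log s)$.
\end{enumerate}
\end{theorem}

By (1), two points of $\fa_X$ are $W$-conjugate if and only if they are $W^\bbC$-conjugate.

\medskip

Let $\Sigma$ be the set of inward unit normals to the walls of $\cC$. For $I\subset\Sigma$ put
$$\fa_I:=I^\perp\subset\fa_X,\qquad \fa_I^+:=\{Y\in\fa_I\mid\la\alpha,Y\ra>0\ \ \forall\alpha\in\Sigma\setminus I\}.$$
Let $W_I\subset W$ be the parabolic subgroup and $\pr_I:\fj\to\fa_I$ the orthogonal projection. A \emph{chamber of $\fa_I$} is a facet of the arrangement of $W$ which is open in $\fa_I$. Every such chamber is $W$-conjugate to a unique $\fa_K^+$, and we call $K$ its \emph{type}.

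\subsection{Boundary degenerations}

The right action of $A$ multiplies $dx$ by a character. So for a rational linear form $\delta$ the operators
$$(R_Yf)(x):=e^{\delta(Y)}f(x\cdot\exp Y)\qquad(Y\in\fa_X)$$
are unitary on $L^2(\mathring X)=L^2(X)$. The logarithms of absolute values of eigenfunctions give an equivariant map from a conull subset of $\mathring X$ to $\fa_X$. Hence the spectral measure of $R$ is of Lebesgue class.

Fix a rational $Y\in\fa_I^+$. Taking lowest terms identifies the graded algebra of $\bbR[\bX]$ with respect to $v_Y$ with a subalgebra of $\bbR[\mathring\bX]$, which becomes all of $\bbR[\mathring\bX]$ once $F$ is inverted. This subalgebra carries an algebraic action of $\bG$, with the same highest weight vectors as before. We let $\bX_I$ be the union of the $\bG$-translates of $\mathring\bX$ in the spectrum of a sufficiently large finitely generated $\bG$-stable subalgebra.

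An algebraic differential operator on $\mathring\bX$ is a finite sum $D=\sum_\gamma D_\gamma$ with
$$R_{-H}D_\gamma R_H=e^{-\la\gamma,H\ra}D_\gamma\qquad(H\in\fa_X).$$
Call $D$ \emph{tame} if all the $\gamma$ which occur are non-negative on $\cC$, and then put $D^I:=\sum_{\gamma\perp\fa_I}D_\gamma$. An operator which preserves the filtrations of $\bbC[\bX]$ by central valuations is tame, since a lowest term of negative degree would annihilate the graded algebra. It induces $D^I$ on the graded algebra. In particular $U(\fg)$ acts by tame operators, and $\xi\in\fg$ acts on $\bX_I$ by $\xi^I$.

It follows that $\bX_I$ depends only on $I$, that it satisfies the assumptions of \S\ref{ssec assumptions} with the same measure on $\mathring X$, and that the right action of $\exp\fa_I$ extends to $X_I$ and commutes with $G$. The variety $\bX_J$ has simple roots $J$ and reflection group $W_J$ (\cite[\S12]{KK}), and its degenerations are the $\bX_I$ with $I\subset J$. We replace $\bX$ by its dense open subset $\bX_\Sigma$.

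\medskip

Write $(\pi_I,\cH_I)$ for $L^2(X_I)$, and $(\pi,\cH)$ for $L^2(X)$. These are representations \emph{on the same Hilbert space} $L^2(\mathring X)$. For rational $Y\in\fa_I^+$ we have, in the strong topology,
\begin{equation}\label{eq strong}
R_{-tY}\pi(g)R_{tY}\to\pi_I(g)\qquad(t\to+\infty).
\end{equation}
Indeed, by the definition of $X_I$ the point $(g(x\cdot s^Y))\cdot s^{-Y}$ tends, for generic $x$, to the translate of $x$ by $g$ in $X_I$. On $C_c(\mathring X)$ we thus have convergence almost everywhere, with constant norms.

\subsection{The spectral parameter}

For a polynomial $p$ on $\fj_{X,\bbC}$, let $D_p$ be the endomorphism of $\bbC[\bX]$ which acts by $p(\chi)$ on the isotypic component of highest weight $\chi$. Let $\cA(X)$ be the algebra of those $p$ for which $D_p$ is a differential operator. It contains the image of $Z(\fg)$. So it is finitely generated, and $\fj_{X,\bbC}\to\Spec\cA(X)$ is finite and surjective.

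\begin{theorem}[Knop, {\cite[\S6]{Kn2}}]\label{thm Knop}
If $p$ is $W^\bbC$-invariant as a function of $\chi+\rho_B$, then $p\in\cA(X)$.
\end{theorem}

Knop defines his isomorphism by passing to a horospherical degeneration. This does not change the action on highest weight vectors, which gives the form above.

\begin{lemma}\label{lem spectral}
There is a projection-valued measure on $\Spec\cA(X)$, acting on $\cH$ and commuting with $G$, such that $D_p$ is given on $C_c^\infty(X)$ by the integral of $p$, for all $p\in\cA(X)$.
\end{lemma}

\begin{proof}
See \S\ref{app spectral}.
\end{proof}

The operators $D_p$ are tame, and $D_p^I$ is the operator attached to $p$ on $X_I$. Thus $\cA(X)\subset\cA(X_I)$. The algebra $\cA(X_I)$ also contains $\chi\mapsto\delta(Y)-\la\chi,Y\ra$ for $Y\in\fa_I$, which corresponds to the generator of $R_{tY}$. So the quantities
$$\theta=W_G(\chi+\rho_B),\qquad\lambda:=\pr_I(\im\chi),\qquad\nu:=W^\bbC\cdot\im\chi$$
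depend only on the image of $\chi$ in $\Spec\cA(X_I)$, and define commuting spectral decompositions of $\cH_I$. We have $R_Y=e^{-i\la\lambda,Y\ra}$ for $Y\in\fa_I$, and $|\lambda|\le|\nu|=|\im\theta|$.

\begin{definition}
Let $\cH_I^0\subset\cH_I$ be the spectral subspace where $|\lambda|=|\im\theta|$. On it, $\nu$ is the orbit of $\lambda$. For a Borel set $C\subset\fa_I$, let $\cH_{I,C}\subset\cH_I^0$ be the subspace where $\lambda\in C$.
\end{definition}

We will show that $\cH_I^0=L^2(X_I)_{\disc}$.

\medskip

Given $\theta$, there are finitely many possibilities for $\lambda$. So there are Borel functions $\lambda_k(\theta)\in\fa_I$, with $|\lambda_k(\theta)|\le|\im\theta|$, and a finite orthogonal $G$-decomposition
\begin{equation}\label{eq branches}
\cH_I=\bigoplus_k\cH_I^{(k)},\qquad\lambda=\lambda_k(\theta)\ \text{ on }\ \cH_I^{(k)}.
\end{equation}

\begin{lemma}\label{lem unique}
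Let $T$ be a bounded $G$-map from $\cH_I$ to a unitary representation, and let $Y\in\fa_I$. If $TR_{tY}\to0$ strongly, then $T=0$.
\end{lemma}

\begin{proof}
For $f\in\cH_I^{(k)}$ the vector $TR_{tY}f=e^{-it\la\lambda_k(\theta),Y\ra}Tf$ has norm $\|Tf\|$.
\end{proof}

\section{Exponents of distributions}

In this section we compute how an $AN$-eigendistribution on $X$ grows along suitable families of test functions. No spectral theory is involved yet.

\subsection{The statement}

We identify distributions with generalized functions using $dx$. A distribution $u$ has \emph{exponent} $\Lambda\in\fa_\bbC$ if $u(anx)=a^{\Lambda+\rho}u(x)$ for $a\in A$ and $n\in N$.

For $x\in X$, let $\fa_x\subset\fa$ be the projection of the stabilizer $(\fa+\fn)_x$. It is the Lie algebra of a subtorus, hence a rational subspace. On any irreducible subvariety it generically varies algebraically in a countable set, so it is generically constant. By Noetherian induction there are only finitely many subspaces $\fa_x$.

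\begin{definition}
A \emph{test family} is a continuous curve $(\phi_t)_{t\ge0}$ in $C_c^\infty(X)$ which is bounded in the space $\cH^\infty$ of smooth vectors. It is \emph{central, with velocity} $Y'\in\fa_I^+$, if there is $f\in\cH_I^\infty$ such that
$$R_{-tY'}\pi(D)\phi_t\to\pi_I(D)f\qquad\text{for all }D\in U(\fg).$$
\end{definition}

\begin{proposition}\label{prop key}
Let $Y\in\fa$ be a dominant cocharacter. There are a dense open $\bG$-stable $\bX'\subset\bX$ and a countable set of test families with the following property. For every distribution $u$ of any exponent $\Lambda$ with $u|_{X'}\ne0$, there is $x\in X$ such that:
\begin{enumerate}
\item $\la\Lambda+\rho,H\ra\in\bbZ$ for every cocharacter $H\in\fa_x$.
\item If $Y\perp\fa_x$, then one of the families satisfies
$$u(\phi_t)=c\,e^{t(\varepsilon-\la\Lambda,Y\ra)},\qquad c\ne0,\quad\varepsilon\ge0.$$
If moreover $\varepsilon=0$, this family is central, with a velocity $Y'$ satisfying $|Y'|\le|Y|$.
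\end{enumerate}
\end{proposition}

For the rest of this section we fix $Y$. Let $\fg=\bigoplus\fg_r$ be the grading by $\operatorname{ad}Y$, and put $\fu:=\fg_{>0}\subset\fn$. For a subspace $V$ of a graded space, $\gr V$ denotes the span of the lowest terms of its elements.

\subsection{Degeneration along a subvariety}

Let $\bZ\subset\bX$ be a smooth, irreducible, locally closed $\mathbf{AN}$-stable subvariety which has real points and for which $\bG\bZ$ is dense. Consider
$$\Phi:\bG\times\bZ\times\Gm\to\bX\times\Gm,\qquad(g,x,s)\mapsto(gs^Yx,s).$$
We let $\Gm$ act on the target by scaling $s$.

\begin{lemma}\label{lem model}
There is a $\bG\times\Gm$-variety $\cX$, with a smooth morphism $s:\cX\to\bbA^1$, such that:
\begin{enumerate}
\item The fiber $\cX_0$ is irreducible, and $\cX\setminus\cX_0$ is an invariant dense open subset of $\bX\times\Gm$.
\item For a dense open $\bZ'\subset\bZ$, the map $\Phi$ extends to a smooth morphism $\bG\times\bZ'\times\bbA^1\to\cX$.
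\item Let $v$ be the restriction to $\bbR(\bX)$ of the valuation along $\cX_0$. If $v=v_{Y'}$ with $Y'\in\fa_I^+$, then the rational map $\mathring\bX\times\bbA^1\dashrightarrow\cX$ given by $(x,s)\mapsto(x\cdot s^{Y'},s)$ is an isomorphism near the generic points of the special fibers. It identifies $\cX_0$ with $\bX_I$, birationally and $\bG$-equivariantly.
\end{enumerate}
\end{lemma}

\begin{proof}
See \S\ref{app model}.
\end{proof}

Write $\Phi_s$ for the map between the fibers over $s$. Fix $x\in Z'$ and put $\bar x:=\Phi_0(1,x)$. By the \emph{twisted action} of $c\in\Gm$ on $\cX$ we mean the scaling by $c$, composed with $c^Y\in\bG$. It corresponds under $\Phi$ to $(g,x,s)\mapsto(c^Ygc^{-Y},x,cs)$. So it fixes $\bar x$, and the surjection
$$d\Phi_0:\fg\oplus T_xZ\to T_{\bar x}\cX_0$$
is graded, with $T_xZ$ in degree $0$. Put $d_r:=\dim(T_{\bar x}\cX_0)_r$.

Let $\fk:=\{\xi\in\fg\mid\xi x\in T_xZ\}$, which contains $\fa+\fn$. For $s\ne0$ the kernel of $d\Phi_s$ at $(1,x)$ consists of the pairs $(\Ad(s^Y)\xi,-\xi x)$ with $\xi\in\fk$. All the $d\Phi_s$ are surjective, so $\ker d\Phi_0$ is the limit of these kernels, which is computed by taking lowest terms. Thus it is spanned by
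\begin{equation}\label{eq kernel}
\big((\gr\fk)_{<0}\oplus\gr\fu_x\big)\times0,\qquad 0\times\fu x,\qquad\{(\xi,-\xi x)\mid\xi\in\fk\cap\fg_0\},
\end{equation}
where $\fu_x$ is the stabilizer of $x$ in $\fu$.

Choose a graded complement $\fs\subset\fg_{\le0}$ to $\gr\fk$ in $\fg$, a graded complement $\fc$ to $\gr\fu_x$ in $\fu$, and a complement $V$ to $\fu x$ in $T_xZ$. Then $T_xX=\fs x\oplus T_xZ$, and $\fc\oplus\fs\oplus V$ is a complement to $\ker d\Phi_s$ for every $s$, including $s=0$. In particular $d_r=\dim\fc_r$ and $d_{-r}=\dim\fs_{-r}$ for $r>0$.

The divisor on $\cX$ of the invariant section defining $dx$ is a multiple of $\cX_0$. So $dx=s^e\,d_sx$ for $s>0$, where $d_sx$ is a positive density along the fibers of $\cX(\bbR)$, smooth down to $s=0$. We evaluate both sides on the image under $d\Phi_s$ of a basis of $\fc\oplus\fs\oplus V$. Since $dx$ is invariant under $s^Y$, we find
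\begin{equation}\label{eq e}
e=-\sum_r r\,d_r.
\end{equation}

\subsection{The moment map}

The next lemma is the reason that only central valuations matter.

\begin{lemma}\label{lem moment}
Suppose that $Y\perp\fa_x$. Then $d_r+d_{-r}\ge\dim\fg_r$ for all $r>0$. If equality holds for all $r>0$, then $v$ is central, and $v=v_{Y'}$ with $|Y'|\le|Y|$.
\end{lemma}

\begin{proof}
Since $Y\perp\fa_x$, there is $\eta\in T_x^*X$ with $\eta(\xi x)=\la Y,\xi\ra$ for all $\xi\in\fa+\fn$. Let $\xi_0$ denote the component of $\xi$ in $\fg_0$. The functional $(\xi,\tau)\mapsto\eta(\xi_0x+\tau)$ on $\fg\oplus T_xZ$ vanishes on (\ref{eq kernel}). So it defines a covector $\zeta\in T^*_{\bar x}\cX_0$, which is fixed by the twisted action.

Let $\mu:T^*\cX_0\to\fg$ be the moment map. Then $\mu(\zeta)\in(Y+\fm+\fn)\cap\fg_0$. The eigenvalues of $\operatorname{ad}\mu(\zeta)$ on $\fg_r$ therefore have real part $r$. For $r\ne0$ it follows that the map
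\begin{equation}\label{eq orbit}
\fg_r\to\big(T_\zeta(T^*\cX_0)\big)_r,\qquad\xi\mapsto\xi\zeta
\end{equation}
is injective, because its composition with $d\mu$ is $\xi\mapsto[\xi,\mu(\zeta)]$. The target has dimension $d_r+d_{-r}$, which proves the inequality.

\medskip

Suppose that equality holds, so that all the maps (\ref{eq orbit}) are bijective. Let $\mathbf C\subset T^*\cX_0$ be the fixed locus of the twisted action. Then $\bG\times\mathbf C\to T^*\cX_0$ is smooth at $(1,\zeta)$, so $\bG\mathbf C$ is dense.

Let $h$ be the function on $T^*\cX_0$ given by pairing with the vector field of the scaling action. Let $[\mu]\in\fj_\bbC$ be a conjugate of the semisimple part of $\mu$. The function
\begin{equation}\label{eq product}
\prod_{w\in W_G}\big(h+\la w[\mu],Y\ra\big)
\end{equation}
is regular and $\bG$-invariant. On $\mathbf C$ we have $\mu\in\fg_0$ and $h=-\la\mu,Y\ra$. So (\ref{eq product}) vanishes on $\mathbf C$, and hence everywhere.

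Let $f\in\bbR(\bX)$ be an $\mathbf{AN}$-eigenfunction of weight $\chi$, and let $\bar f$ be the restriction of $s^{-v(f)}f$ to $\cX_0$. Consider the covector $d\bar f/\bar f$ at a generic real point. There $h=-v(f)$ and $\mu\in-\chi+\fm+\fn$, so we may take $\re[\mu]=-\chi$. The vanishing of (\ref{eq product}) gives
$$v(f)=-\la w\chi,Y\ra\qquad\text{for some }w\in W_G.$$
The case $\chi=0$ says that $v$ is central. The general case says that $|\la\chi,Y'\ra|\le|\chi||Y|$ on a lattice spanning $\fa_X$, so $|Y'|\le|Y|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop key}}

By Noetherian induction there is a finite chain of closed $\mathbf{AN}$-stable subvarieties $\bX=\bX^0\supset\bX^1\supset\dots\supset\emptyset$ such that every stratum $\bZ=\bX^j\setminus\bX^{j+1}$ with real points has the following properties:
\begin{itemize}
\item $\bZ$ is smooth and irreducible, and $\fa_x$ and $\dim\fn_x$ are constant on $Z$.
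\item If $\bG\bZ$ is dense, then $\bZ=\mathbf{AN}\bZ'$, with $\bZ'$ as in Lemma \ref{lem model}.
\end{itemize}
Let $\bX'$ be the complement of the closures of those $\bG\bZ$ which are not dense.

Given $u$, let $Z$ be the first stratum which meets $X'\cap\operatorname{supp}u$. Then $\bG\bZ$ is dense. The support of $u$ is $AN$-stable and $AN$ is Zariski dense in $\mathbf{AN}$, so the support contains a point $x\in Z'\cap X'$. On the open set $X'\setminus X^{j+1}$ the distribution $u$ is supported in $Z$.

\medskip

\emph{Integrality.} Let $H\in\fa_x$ be a cocharacter. For $x'\in Z$ near $x$ we can choose $n(x')\in\fn$, smoothly in $x'$, such that $H+n(x')$ stabilizes $x'$. Extend $n$ smoothly to a neighborhood of $x$ in $X$. We get a vector field $\vartheta$ which vanishes on $Z$ and satisfies $\vartheta u=\la\Lambda+\rho,H\ra u$.

Locally $u$ has finite transversal order along $Z$. On its top order part, $\vartheta$ acts by a bundle endomorphism, induced by its linearization on the normal bundle. This endomorphism has integer eigenvalues, because the semisimple part of $H+n(x')$ is a cocharacter fixing $x'$. Since the top order part is non-zero, (1) follows.

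\medskip

\emph{The families.} Fix $x_0\in Z'\cap X'$, and let $\fs$ and $d_r$ be the data at $x_0$. Take a homogeneous basis of $\fs$, of degrees $-r_i\le0$, with coordinates $z_i$. Choose a small box $Q\subset\fs$ around $0$, and small neighborhoods $O\subset Z'$ of $x_0$ and $U_0\subset\exp\fu$ of $1$. We can arrange that:
\begin{itemize}
\item $(z,x')\mapsto\exp(z)x'$ identifies $Q\times O$ with a relatively compact open subset of $X'\setminus X^{j+1}$, which meets $Z$ exactly in $z=0$.
\item $\Psi_s(n,z,x'):=\Phi_s(n\exp z,x')$ is a submersion on $U_0\times Q\times O$, for all $s\in[0,1]$.
\end{itemize}
For the second condition we use that $\fc\oplus\fs\oplus V$ is a complement to $\ker d\Phi_s$.

Fix a smooth compactly supported density $m_U$ of mass $1$ on $U_0$, and $\psi\in C_c^\infty(Q)$ equal to $1$ near $0$. For a multi-index $k$ and a smooth compactly supported density $m_Z$ on $O$, put
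$$m:=m_U\otimes z^k\psi(z)\,dz\otimes m_Z,\qquad(\Psi_s)_*m=f_s\,d_sx.$$
The $f_s$ form a smooth compactly supported function on the part of $\cX(\bbR)$ over $[0,1]$. Define
$$\phi_t:=s^{-e/2}f_s\in C_c^\infty(X),\qquad s=\exp(-t).$$
For $D\in U(\fg)$ we have $\|\pi(D)\phi_t\|^2=\int|Df_s|^2\,d_sx$, which converges as $s\to0$. So this is a test family. We cover $Z'\cap X'$ by countably many sets $O$, and let $m_Z$ run over a countable dense set. Doing this for all $k$ and all strata gives a countable set of families, independent of $u$.

\medskip

\emph{The pairing with $u$.} Take $O$ containing $x$. On $Q\times O$ we have a finite expansion
$$u(\exp(z)x')=\sum_k\partial^k\delta_0(z)\,u_k(x'),$$
with $\delta_0$ the Dirac distribution. Choose $k$ and $m_Z$ with $\int u_k\,m_Z\ne0$. By the transformation rule of $u$,
$$u(n\exp(z)s^Yx')=s^{\la\Lambda+\rho,Y\ra}\,u\big(\exp((s^{r_i}z_i)_i)\,x'\big).$$
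Therefore, for some $c\ne0$,
$$u(\phi_t)=s^{e/2}\int(\Psi_s^*u)\,m=c\,s^{\,e/2+\la\Lambda+\rho,Y\ra-\sum_i r_i(k_i+1)}.$$
We have $\sum_ir_i=\sum_{r>0}rd_{-r}$ and $\la\rho,Y\ra=\frac12\sum_{r>0}r\dim\fg_r$. Together with (\ref{eq e}), this gives $u(\phi_t)=c\,s^{\la\Lambda,Y\ra-\varepsilon}$, where
$$\varepsilon=\frac12\sum_{r>0}r\,(d_r+d_{-r}-\dim\fg_r)+\sum_ir_ik_i.$$
If $Y\perp\fa_x=\fa_{x_0}$, then $\varepsilon\ge0$ by Lemma \ref{lem moment}.

Suppose that $\varepsilon=0$. The same lemma gives $v=v_{Y'}$ with $|Y'|\le|Y|$, say $Y'\in\fa_I^+$. Under the map in Lemma \ref{lem model}(3), the density $d_sx$ pulls back to $dx$: the two differ by a power of $s$, and both have a non-zero limit. So $R_{-tY'}\pi(D)\phi_t$ is the pullback of $Df_s$. It converges almost everywhere to $\pi_I(D)f_0$, and the norms converge too. Hence it converges in $L^2(\mathring X)$, and the family is central with velocity $Y'$. \qed

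\section{Exponents in the spectrum}

In this section we apply Proposition \ref{prop key} to the representations which occur in $L^2(X)$. We fix its data for all dominant cocharacters $Y$ at once, so that there are still countably many test families.

\medskip

Let $\cK\subset\cH$ be a closed $G$-stable subspace, decomposed into irreducibles as $\int^\oplus\cK_\omega\,d\omega$. By the theorem of Gelfand and Kostyuchenko (see \cite{Be}), the orthogonal projection $C_c^\infty(X)\to\cK$ is given by continuous $G$-maps $\beta_\omega:C_c^\infty(X)\to\cK_\omega^\infty$. Let $\theta_\omega$ be the infinitesimal character of $\cK_\omega$.

\begin{proposition}\label{prop spectrum}
For almost all $\omega$ the following hold.
\begin{enumerate}
\item $\re\theta_\omega$ lies in a rational $W_G$-stable lattice in $\fj$ which depends only on $X$.
\item Let $0<b<|\im\theta_\omega|$, and choose a sign. Then there are a central family $(\phi_t)$ in our countable set, with velocity $Y'$, and a continuous functional $\ell$ on $\cK_\omega^\infty$, such that
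$$\ell(\beta_\omega\phi_t)=e^{-it\tau}\qquad\text{for some real }\tau\text{ with }\pm\tau>b|Y'|.$$
\end{enumerate}
\end{proposition}

\begin{proof}
After discarding a null set, $\beta_\omega$ is non-zero on each of the dense subspaces $C_c^\infty(X')\subset\cH$. By Fubini's theorem we may also assume that
\begin{equation}\label{eq tempered}
\int_0^\infty\|\beta_\omega(\pi(D)\phi_t)\|^2\,\frac{dt}{(1+t)^2}<\infty
\end{equation}
for all our families and all $D\in U(\fg)$.

Choose a finite set $\mathcal F$ of cocharacters of $\mathbf A$, each divisible by $2$, which is stable under the Weyl group of $(\fg,\fa)$. We require that it contain a basis of every $\fa_x$, and a positive integral multiple of $n_0\alpha^\vee$ for every root $\alpha$. By (P1), embed $\cK_\omega^\infty$ into $\Ind_P^G(\sigma\otimes e^\Lambda)$. Put
$$\fb:=\operatorname{span}\{H\in\mathcal F\mid\la\Lambda,H\ra\in\bbZ\}.$$
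Its orthogonal complement $\fb^\perp\subset\fa$ is rational and contains $\im\Lambda$.

Let $Y\in\fb^\perp$ be a cocharacter. If $\alpha$ is simple and $\alpha(Y)<0$, then $\alpha^\vee\notin\fb$. By (P2) we may then apply $s_\alpha$ to $\sigma$, $\Lambda$, $\fb$ and $Y$ simultaneously. This changes neither $\la\Lambda,Y\ra$ nor $|Y|$, and after finitely many steps $Y$ is dominant.

Evaluation at $1\in G$, followed by a functional on $\sigma$, is a continuous functional $\ell$ on $\cK_\omega^\infty$. The distribution $u:=\ell\circ\beta_\omega$ has exponent $\Lambda$. Since $X'$ is $G$-stable, we can choose $\ell$ so that $u|_{X'}\ne0$. By Proposition \ref{prop key}(1) we have $\fa_x\subset\fb$, so $Y\perp\fa_x$. Part (2) of that proposition and (\ref{eq tempered}) give
$$\re\la\Lambda,Y\ra\ge\varepsilon\ge0.$$
The same argument applies to $-Y$. Hence $\re\la\Lambda,Y\ra=0$ and $\varepsilon=0$, for every cocharacter $Y\in\fb^\perp$.

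Thus $\re\Lambda$ lies in $\fb$, and it is integral on a basis of $\fb$ taken from the finite set $\mathcal F$. The infinitesimal character of $\sigma$ is real and lies in a fixed rational lattice. This proves (1).

For (2), note that $|\im\Lambda|=|\im\theta_\omega|$. Choose $Y\in\fb^\perp$ with direction so close to that of $\pm\im\Lambda$ that $\tau:=\la\im\Lambda,Y\ra$ satisfies $\pm\tau>b|Y|$. Since $\varepsilon=0$, the resulting family is central with $|Y'|\le|Y|$. It remains to rescale $\ell$.
\end{proof}

\section{Bernstein morphisms}

In this section we construct the maps $B_I$, and show that they are isometric on each chamber.

\subsection{Existence}

\begin{theorem}\label{thm B}
There is a unique bounded $G$-map $B_I:\cH_I\to\cH$ such that
\begin{equation}\label{eq B}
\|B_IR_{tY}f-R_{tY}f\|\to0\qquad(t\to+\infty)
\end{equation}
for all $f\in\cH_I$ and $Y\in\fa_I^+$. It satisfies (\ref{eq B}) also for $Y\in\fa_K^+$ with $K\subset I$, and it commutes with $R_H$ for $H\in\fa_\Sigma$. If $B_I^J:\cH_I\to\cH_J$, for $I\subset J$, denotes the corresponding map for the variety $X_J$, then $B_JB_I^J=B_I$.
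\end{theorem}

The proof rests on the following expansion, which uses Proposition \ref{prop spectrum}(1).

\begin{lemma}\label{lem ODE}
Fix a rational $Y\in\fa_I^+$. There are $\epsilon>0$, a finite Borel partition of $\fj_\bbC/W_G$, and on each part finitely many pointwise distinct real Borel functions $\tau_j$, with the following property. Let $E$ be the spectral projection of $\cH$ for one of the parts, let $f\in C_c^\infty(\mathring X)$ and let $H\in\cC$. Then there are $v_j\in E\cH$ with
$$ER_{H+tY}f=\sum_je^{it\tau_j(\theta)}v_j+O(e^{-\epsilon t})\qquad(t\ge0),$$
where the implied constant does not depend on $H$.
\end{lemma}

\begin{proof}
See \S\ref{app ODE}.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm B})]
Keep the notation of the lemma. The contractions
$$\frac1T\int_0^Te^{-it\tau_j(\theta)}ER_{tY}\,dt$$
converge on $C_c^\infty(\mathring X)$ as $T\to\infty$, so they converge strongly to an operator $b_j:\cH_I\to\cH$. By (\ref{eq strong}) it is a $G$-map. We have $b_jR_{tY}=e^{it\tau_j(\theta)}b_j$ and $v_j=b_jR_Hf$. Let $B_I$ be the sum of the $b_j$ over all $j$ and all parts. The lemma then says that
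$$\|(B_I-1)R_{H+tY}f\|=O(e^{-\epsilon t}),$$
uniformly in $H\in\cC$. If $Y_1\in\fa_K^+$ with $K\subset I$, then $Y_1-cY\in\cC$ for small $c>0$. This gives (\ref{eq B}) for $Y_1$, first on $C_c^\infty(\mathring X)$ and then on $\cH_I$ by density.

Uniqueness follows from Lemma \ref{lem unique}. The operators $R_{-H}B_IR_H$ for $H\in\fa_\Sigma$, and $B_JB_I^J$, also satisfy (\ref{eq B}) on $\fa_I^+$. So they are equal to $B_I$.
\end{proof}

\subsection{Restriction to a chamber}

For $K\subset\Sigma$, let $\cH[K]\subset\cH$ be the spectral subspace where the orbit $\nu$ meets $\fa_K^+$. By Theorem \ref{thm KK}(1) these subspaces are mutually orthogonal.

\begin{proposition}\label{prop isometry}
The map $B_I$ intertwines the spectral measures of $\nu$ on $\cH_I$ and on $\cH$. If $C$ is a chamber of $\fa_I$ of type $K$, then $B_I$ maps $\cH_{I,C}$ isometrically into $\cH[K]$.
\end{proposition}

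\begin{proof}
Let $E$ be the spectral projection for a bounded set of values of $\theta$, on either space. For $p\in\cA(X)$ the operators $ED_p$ and $ED_p^I$ extend to bounded normal $G$-maps. Put $T:=ED_pB_I-B_IED_p^I$. For $f\in C_c^\infty(\mathring X)$ and $Y\in\fa_I^+$, (\ref{eq B}) and tameness give
$$TR_{tY}f=E(D_p-D_p^I)R_{tY}f+o(1)=o(1).$$
So $T=0$ by Lemma \ref{lem unique}. By the Fuglede--Putnam theorem, $B_I$ intertwines the spectral measures of $\cA(X)$. By Theorem \ref{thm Knop} these determine the spectral measures of $\nu$.

On $\cH_{I,C}$, the parameter $\lambda$ is the only point of the orbit $\nu$ which lies in $C$. So $B_I\cH_{I,C}\subset\cH[K]$, and $R_{tY}$ acts on $\cH_{I,C}$ by a function of $\nu$ of modulus $1$. For $f\in\cH_{I,C}$ we conclude that $\|B_If\|=\|B_IR_{tY}f\|$, which tends to $\|f\|$ by (\ref{eq B}).
\end{proof}

\section{The Plancherel decomposition}

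In this section we show that the isometries of Proposition \ref{prop isometry} are surjective, and deduce the main theorems.

\subsection{The dominant and antidominant chambers}

\begin{theorem}\label{thm Plancherel}
For either choice of sign, the maps $B_I$ give a unitary isomorphism
$$\bigoplus_{I\subset\Sigma}\cH_{I,\pm\fa_I^+}\xrightarrow{\ \cong\ }L^2(X).$$
Moreover, for almost all $\lambda\in\fa_I$ the fiber of $\cH_I^0$ over $\lambda$ is $L^2(X_I,\lambda)_{\disc}$.
\end{theorem}

\begin{proof}
Fix the sign. The chambers $\pm\fa_I^+$ have distinct types, so the map is an isometry by Proposition \ref{prop isometry}. Let $\cK$ be the orthogonal complement of its image, and decompose it as $\int^\oplus\cK_\omega\,d\omega$. For $v\in\cH$, write $v_\omega$ for the components of its projection to $\cK$.

Call a pair $(I,k)$, with $k$ as in (\ref{eq branches}), \emph{extremal} at $\omega$ if
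$$|\lambda_k(\theta_\omega)|=|\im\theta_\omega|\quad\text{and}\quad\pm\lambda_k(\theta_\omega)\in\overline{\fa_I^+}.$$
The corresponding spectral subspace of $\cH_I^{(k)}$ lies in $\cH_{I,\pm\fa_I^+}$, since the boundary of $\fa_I^+$ is a null set. Hence, for $f\in\cH_I^{(k)}$, we have $(B_If)_\omega=0$ for almost all $\omega$ at which $(I,k)$ is extremal.

Let $(\phi_t)$ be one of our central families, with velocity $Y'\in\fa_I^+$ and limit $f=\sum_kf^{(k)}$. By (\ref{eq B}), $\phi_t-B_IR_{tY'}f\to0$ in $\cH^\infty$. By Fatou's lemma, for almost all $\omega$ and every Sobolev norm on $\cK_\omega^\infty$,
\begin{equation}\label{eq mean}
\liminf_{T\to\infty}\frac1T\int_0^T\Big\|\beta_\omega\phi_t-\sum_ke^{-it\la\lambda_k(\theta_\omega),Y'\ra}(B_If^{(k)})_\omega\Big\|^2dt=0,
\end{equation}
where the sum runs only over the $k$ for which $(I,k)$ is not extremal.

Fix $\omega$ for which this holds for all our central families, and for which Proposition \ref{prop spectrum} holds. Suppose that $\im\theta_\omega\ne0$. There are finitely many non-extremal pairs $(I,k)$. By the equality case of the Cauchy--Schwarz inequality, there is $0<b<|\im\theta_\omega|$ such that all of them satisfy
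$$\pm\la\lambda_k(\theta_\omega),Y'\ra\le b|Y'|\qquad\text{for all }Y'\in\overline{\fa_I^+}.$$
Take the family and the functional $\ell$ which Proposition \ref{prop spectrum}(2) gives for this $b$, and apply $\ell$ in (\ref{eq mean}). We find that $e^{-it\tau}$ is a linear combination of the exponentials $e^{-it\la\lambda_k(\theta_\omega),Y'\ra}$ with $(I,k)$ not extremal. This contradicts $\pm\tau>b|Y'|$.

So $\im\theta=0$ on $\cK$, and therefore $\cK\subset\cH_\Sigma^0$. But $B_\Sigma=1$ and $\fa_\Sigma^+=\fa_\Sigma$, so $\cH_\Sigma^0$ lies in the image. Thus $\cK=0$.

\medskip

It suffices to prove the last assertion for $I=\Sigma$, since it can then be applied to $X_I$. By Proposition \ref{prop spectrum}(1), almost every fiber of $\cH_\Sigma^0$ involves only countably many infinitesimal characters. Each of them belongs to finitely many irreducible unitary representations, so the fiber decomposes discretely.

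The orthogonal complement of $\cH_\Sigma^0$ is isomorphic, compatibly with $\fa_\Sigma$, to the sum of the $\cH_{K,\fa_K^+}$ with $K\ne\Sigma$. The fiber of such a summand over a point of $\fa_\Sigma$ is a Lebesgue direct integral over $\lambda$ in part of an affine subspace of positive dimension, and on it $|\im\theta|=|\lambda|$. The level sets of $|\lambda|$ are null, so this fiber has no irreducible subrepresentation.
\end{proof}

\begin{remark}
The variety $\bX_\emptyset$ is, birationally, parabolically induced from $\bX_{\mathrm{el}}$ (see \cite{KK}), and the theorem applied to it shows that $\cH_\emptyset^0=\cH_\emptyset$. So the most continuous part of $L^2(X)$ is explicit: it is the integral over $\lambda\in\cC$ of the representations induced from $L^2(X_{\mathrm{el}},\lambda)$.
\end{remark}

\subsection{The other chambers}

\begin{proposition}\label{prop chambers}
For every chamber $C$ of $\fa_I$, of type $K$, the map $B_I:\cH_{I,C}\to\cH[K]$ is unitary.
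\end{proposition}

\begin{proof}
For $C=\pm\fa_I^+$ this follows from Theorem \ref{thm Plancherel}, because the spaces $\cH[K]$ are orthogonal. This covers all chambers when $|\Sigma\setminus I|\le1$.

Fix $K$. The pairs $(I,C)$ of type $K$ correspond bijectively to the chambers $D$ of $\fa_K$, by the rule $C=w\fa_K^+$, $wD=\fa_I^+$. It is enough to show that adjacent chambers $D$ and $D'$ give the same image.

Let $(I,w)$ and $(I',w')$ correspond to them. Both $w$ and $w'$ carry the common wall of $D$ and $D'$ to a face of $\cC$, necessarily the same face $\fa_J^+$. So $w'w^{-1}\in W_J$, and $I$ and $I'$ are subsets of $J$ with $|J|-1$ elements. We apply the case already proved, and Proposition \ref{prop isometry}, to the variety $X_J$. They show that $B_I^J$ maps $\cH_{I,w\fa_K^+}$ onto the spectral subspace of $\cH_J$ where the orbit $\nu$, formed for $X_J$, meets $W_Jw\fa_K^+$. The same holds for $(I',w')$, and $W_Jw=W_Jw'$. So the two images in $\cH_J$ coincide, and it remains to apply $B_J$.
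\end{proof}

\subsection{Scattering operators}

If $w\fa_I=\fa_J$, then the coset $wW_I$ contains exactly one element of $W(I,J)$. Let $c(I)$ be the number of chambers of $\fa_I$. From now on we write $\cH_I^{\disc}$ for $\cH_I^0$, and $p_I$ for the orthogonal projection onto it.

\begin{theorem}\label{thm scattering}\
\begin{enumerate}
\item For $w\in W(I,J)$ there is a unique bounded operator $S_w:\cH_I\to\cH_J$ such that
$$B_JS_w=B_I,\qquad S_wR_Y=R_{wY}S_w\quad(Y\in\fa_I).$$
It is a unitary $G$-map, and it carries $\cH_I^{\disc}$ onto $\cH_J^{\disc}$. One has $S_{w'}S_w=S_{w'w}$, and $S_wB_K^I=B_{wK}^JS_w$ for $K\subset I$.
\item On $\cH_I^{\disc}$ one has $p_JB_J^*B_I=\sum_{w\in W(I,J)}S_w$.
\item The map $v\mapsto(c(I)^{-1/2}p_IB_I^*v)_I$ is a unitary isomorphism
$$L^2(X)\xrightarrow{\ \cong\ }\Big\{(f_I)\in\bigoplus_I\cH_I^{\disc}\ \Big|\ S_wf_I=f_J\ \ \forall w\in W(I,J)\Big\}.$$
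\end{enumerate}
\end{theorem}

\begin{proof}
By (\ref{eq B}), a subspace of $\cH_J$ which is stable under $R(\fa_J)$ and annihilated by $B_J$ is zero. We apply this to the image of a difference of two operators. It gives the uniqueness in (1), and also the last two identities in (1) once the $S_w$ are known to exist.

For a chamber $C$ of $\fa_I$, define $S_w$ on $\cH_{I,C}$ as $B_I$ followed by the inverse of $B_J|_{\cH_{J,wC}}$. By Proposition \ref{prop chambers} this gives a unitary $G$-map $\cH_I^{\disc}\to\cH_J^{\disc}$. It preserves $\nu$, so it carries $\lambda$ to $w\lambda$.

For $K\subset I$, let $\fa_K^{I,+}\subset\fa_K$ be the cone on which the elements of $I\setminus K$ are positive. Theorem \ref{thm Plancherel}, applied to $X_I$, gives
$$\cH_I=\bigoplus_{K\subset I}B_K^I\,\cH_{K,\fa_K^{I,+}},$$
and similarly for $J$. Since $w\fa_K^{I,+}=\fa_{wK}^{J,+}$, the rule $S_wB_K^If:=B_{wK}^JS_wf$ on these summands defines a unitary $G$-map $\cH_I\to\cH_J$. It has the required properties by Theorem \ref{thm B}. This proves (1).

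For $f\in\cH_{I,C}$, the component of $B_J^*B_If$ in $\cH_{J,C'}$ vanishes unless $C$ and $C'$ have the same type. In that case $C'=wC$ for a unique $w\in W(I,J)$, and the component is $S_wf$. This proves (2).

A vector $v\in\cH[K]$ has a component of norm $\|v\|$ for each pair $(I,C)$ of type $K$. There are $c(K)$ such pairs, and $c(I)=c(K)$ for each of them. So the map in (3) is an isometry. Its image is invariant, because $S_w^*B_J^*=B_I^*$. An invariant family is determined by its components in the spaces $\cH_{I,\fa_I^+}$, and by Theorem \ref{thm Plancherel} all values of these components are attained.
\end{proof}

\begin{remark}
Let $X^\flat\subset X$ be a $G$-stable Borel set, for instance a single orbit $G/H$ in $(\bG/\mathbf H)(\bbR)$. Multiplication by its indicator function commutes with $\pi$ and $R$. So it commutes with all the $\pi_I$, $B_I$ and $S_w$, and the theorems above restrict to $L^2(X^\flat)$.
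\end{remark}

\subsection{The geometric lemma}

\begin{theorem}\label{thm geometric}
For $I,J\subset\Sigma$ one has
$$B_J^*B_I=\sum_wB^J_{J\cap wI}\;S_w\;\big(B^I_{I\cap w^{-1}J}\big)^*,$$
where $w$ runs over the representatives of minimal length of $W_J\backslash W/W_I$.
\end{theorem}

\begin{proof}
By uniqueness, the scattering operators of $X_J$ are those of $X$ which are indexed by elements of $W_J$. Let $K\subset\Sigma$ and $f\in\cH_K^{\disc}$. A coset in $W_J\backslash W$ is fixed by $W_K$ if and only if it contains an element $y$ with $yK\subset J$, and then $B^J_{yK}S_yf$ depends only on the coset. We claim that, summing over these cosets,
\begin{equation}\label{eq cosets}
B_J^*B_Kf=\sum_{W_Jy}B^J_{yK}S_yf.
\end{equation}
Indeed, the vectors $B_L^Jf'$ with $L\subset J$ and $f'\in\cH_L^{\disc}$ span $\cH_J$. By Theorem \ref{thm scattering}(2), for $X$ and for $X_J$, both sides have inner product $\sum_{w\in W(K,L)}(S_wf,f')$ with $B_L^Jf'$.

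Now let $K\subset I$, and apply both sides of the theorem to $B_K^If$; such vectors span $\cH_I$. The left side gives (\ref{eq cosets}). On the right side we use (\ref{eq cosets}) for the variety $X_I$, and obtain $\sum_w\sum_yB^J_{wyK}S_{wy}f$, where $y$ runs over the $W_K$-fixed cosets in $W_{I\cap w^{-1}J}\backslash W_I$. For $w$ of minimal length, $W_I\cap w^{-1}W_Jw=W_{I\cap w^{-1}J}$. So $(w,y)\mapsto W_Jwy$ is a $W_I$-equivariant bijection
$$\coprod_wW_{I\cap w^{-1}J}\backslash W_I\to W_J\backslash W,$$
and the two sums agree.
\end{proof}

\begin{remark}
In particular $B_\emptyset^*B_\emptyset=\sum_{w\in W}S_w$. So a Bernstein morphism is in general not an isometry on all of $L^2(X_I)$, and the isometry mentioned in \cite[\S5]{Yo} should be understood chamber by chamber.
\end{remark}

\appendix

\section{Proofs of Lemmas}

\subsection{Proof of Lemma \ref{lem spectral}}\label{app spectral}

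Differential operators act faithfully on $\bbC[\bX]$, and the invariant ones preserve its isotypic components. So $D_p$ commutes with every invariant differential operator, in particular with the formal adjoints $D_q^*$. The $D_p$ and their adjoints thus generate a commutative $*$-algebra, which is integral over $Z(\fg)$.

Let $D$ be a symmetric element of this algebra, and write $D^m=\sum_{j<m}z_jD^j$ with $z_j\in Z(\fg)$. For $f\in C_c^\infty(X)$ put $N(f):=\sum_{j\le m}\|D^jf\|$. Let $q(f)$ stand for a finite sum of terms $\|z'f\|$ with $z'\in Z(\fg)$. We claim that for all $j<m$, $z\in Z(\fg)$ and $\epsilon>0$ there is such a $q$ with
$$\|zD^jf\|\le\epsilon N(f)+q(f).$$
This is clear for $j=0$. It follows in general by induction from $\|zD^jf\|^2\le\|D^{j+1}f\|\,\|z^*zD^{j-1}f\|$. The claim gives $N(f)\le\frac12N(f)+q(f)$, and hence $\|Df\|\le2q(f)$.

The space $C_c^\infty(X)$ is dense in $\cH$ and $G$-stable, so it is dense in $\cH^\infty$. Our $*$-algebra therefore acts on $\cH^\infty$ by continuous $G$-maps, with the same estimates. Let $E$ be the spectral projection for a bounded set of values of $\theta$. Then $DE$ extends to a bounded $G$-map, so $DE=EDE$, and taking adjoints gives $ED=EDE$ on $\cH^\infty$. On $E\cH$ the $D_p$ are thus commuting bounded normal operators. We apply the spectral theorem to them, and let the bounded set grow. \qed

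\subsection{Proof of Lemma \ref{lem model}}\label{app model}

The map $\Phi$ is dominant, so it embeds $\bbR(\bX)(s)$ into $\bbR(\bG\times\bZ)(s)$. Let $\tilde v$ be the restriction of $\operatorname{ord}_{s=0}$. It is $\bG$-invariant. It is also $\Gm$-invariant, since $(g,x,s)\mapsto(gc^{-Y},x,cs)$ lifts the scaling by $c$. The transcendence degree of an extension of residue fields is at most that of the extension of valued fields. So the residue field of $\tilde v$ has transcendence degree $\dim\bX$.

Since $\bX$ is quasi-affine and $\tilde v(s)=1$, every unit of the valuation ring is a quotient of two elements of $\bbR[\bX][s^{\pm1}]$ of valuation $0$. We can therefore choose a finitely generated $\bG\times\Gm$-stable subalgebra of $\bbR[\bX][s^{\pm1}]$, containing $s$, on which $\tilde v\ge0$, whose fraction field is $\bbR(\bX)(s)$, and whose image in the residue field has transcendence degree $\dim\bX$.

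On the normalization of its spectrum, the center of $\tilde v$ is an invariant prime divisor $\cX_0$, along which $s$ vanishes to first order. Removing an invariant closed subset which does not contain $\cX_0$, we obtain $\cX$ as in (1), with $s$ smooth.

By construction, $\Phi$ is defined at the generic point of $\{s=0\}$ and maps it to the generic point of $\cX_0$. By generic smoothness, $\Phi$ is smooth there. The locus where $\Phi$ is defined and smooth is open and $\bG\times\Gm$-stable, which gives (2).

By $\Gm$-invariance, $\tilde v(\sum f_ns^n)=\min_n(v(f_n)+n)$ for $f_n\in\bbR[\bX]$. If $v=v_{Y'}$, then by Theorem \ref{thm KK}(3) this is the order at $s=0$ after the substitution $x\mapsto x\cdot s^{Y'}$. So the two special fibers in (3) have the same local ring. Passing to the residue field is the operation of taking lowest terms, which was used to define the action on $\bX_I$. \qed

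\subsection{Proof of Lemma \ref{lem ODE}}\label{app ODE}

Consider the monic polynomial
$$p(T):=\prod_{w\in W_G}\big(T-\delta(Y)+\la w\theta-\rho_B,Y\ra\big)=\sum_kz_k(\theta)T^k,\qquad z_k\in Z(\fg).$$
Let $\partial_Y$ be the generator of $R_{tY}$. Then $\sum_k\pi_I(z_k)\partial_Y^k=0$, as one checks on the isotypic components of $\bbC[\bX_I]$.

Put $\varphi(t):=R_{H+tY}f$, regarded as a curve in $\cH$. All estimates below are meant in each of the norms $\|(1+|\theta|)^nv\|$, and are uniform in $H\in\cC$. These norms are dominated by finite sums of seminorms $\|\pi(z)v\|$ with $z\in Z(\fg)$, and Borel functions of $\theta$ of polynomial growth act continuously for them. Since $U(\fg)$ acts by tame operators, $\varphi$ and its derivatives are bounded. For the same reason the curve
$$p(\partial_t)\varphi=\sum_k\big(\pi(z_k)-\pi_I(z_k)\big)R_{H+tY}\partial_Y^kf$$
and its derivatives are $O(e^{-\epsilon t})$, for some $\epsilon>0$.

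By Proposition \ref{prop spectrum}(1), after decreasing $\epsilon$, every root of $p$ is either purely imaginary or has real part of absolute value at least $2\epsilon$, for almost all $\theta$. Label the roots by Borel functions. Partition the values of $\theta$ according to the signs of the real parts of the roots and the coincidences among them. We now work on one part, and omit $E$.

Write $p=p_0p_1$, where $p_0$ collects the purely imaginary roots $i\tau_j$. The resultant of $p_0$ and $p_1$ is bounded away from $0$. So $1=q_0p_0+q_1p_1$, where the coefficients of $q_0$ and $q_1$ have polynomial growth in $\theta$. Accordingly $\varphi=\varphi_1+\varphi_0$, with
$$\varphi_1:=(q_0p_0)(\partial_t)\varphi,\qquad\varphi_0:=(q_1p_1)(\partial_t)\varphi.$$
These curves have bounded derivatives of all orders, and $p_i(\partial_t)\varphi_i=O(e^{-\epsilon t})$ for $i=0,1$.

Suppose that $\psi$ is bounded and $(\partial_t-\kappa)\psi=O(e^{-\epsilon t})$, where $\kappa$ is a root of $p_1$. Then $\psi=O(e^{-\epsilon t})$, by integrating from $0$ if $\re\kappa<0$ and from $+\infty$ if $\re\kappa>0$. Removing the factors of $p_1$ one at a time, we get $\varphi_1=O(e^{-\epsilon t})$.

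Integrating repeatedly from $+\infty$, we find $\psi=O(e^{-\epsilon t})$ with $p_0(\partial_t)(\varphi_0-\psi)=0$. In the direct integral over $\theta$, the curve $\varphi_0-\psi$ is then fiberwise of the form $\sum_je^{it\tau_j}v_j(t)$ with polynomials $v_j$. The mean square of such a function over $[0,T]$ tends to infinity if some $v_j$ is non-constant, and to $\sum_j\|v_j\|^2$ otherwise. Since $\varphi_0-\psi$ is bounded, Fatou's lemma shows that the $v_j$ are almost everywhere constant in $t$, and that they define vectors in $E\cH$. Thus
$$\varphi=\sum_je^{it\tau_j(\theta)}v_j+\psi+\varphi_1,$$
which is the required expansion. \qed

\end{document}
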